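# Scattering diagrams in the elliptic Hall algebra and symplectic leaves of moduli spaces of sheaves on $\mathbb P^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that restriction to an anticanonical elliptic curve $E$ lifts the wall-crossing formula for a surface from the quantum torus to the derived Hall algebra of $E$. No $\mathrm{Ext}^2$ vanishing is needed. For $\mathbb P^2$, and more generally for surfaces with a full strong exceptional collection, we identify the resulting scattering diagram with an explicit one in the elliptic Hall algebra.

This determines the Hodge–Deligne polynomial of every symplectic leaf of every fine moduli space of stable sheaves on $\mathbb P^2$, in any rank. For semisimple restrictions, these polynomials have an $S_3$ symmetry. A one-parameter specialization gives the intersection Betti numbers of all moduli spaces of semistable sheaves on $\mathbb P^2$.

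## 0. Introduction

### 0.1. Overview

Bousseau [B1] computed the intersection cohomology of the moduli spaces $M_\gamma$ of semistable sheaves on $\mathbb P^2$ with a scattering diagram valued in a quantum torus. The integration map to the quantum torus remembers only the class of an object, and it is multiplicative only when suitable $\mathrm{Ext}^2$ groups vanish.

A smooth cubic $E\subset\mathbb P^2$ carries finer information. It defines a Poisson structure on the moduli space of stable sheaves, whose symplectic leaves are the loci where the derived restriction to $E$ is fixed [Bo, R]. These leaves are in general noncompact and not of Hodge–Tate type. We show that wall-crossing can be performed while remembering the restriction.

Let $S$ be a smooth projective surface over a field $k$ with $q$ elements. Let $i\colon E\hookrightarrow S$ be a smooth, geometrically connected anticanonical curve, and write $i^*$ for derived restriction. Put $\nu=-\sqrt q$. The Hall algebra $(\mathcal H,\star)$ of $\mathrm D^b(E)$ has a basis $[G]$ indexed by isomorphism classes. For a set $\mathcal T$ of isomorphism classes in $\mathrm D^b(S)$, define
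$$\Psi(\mathcal T)=\sum_{F\in\mathcal T}\frac{\nu^{\chi(F,F)}}{|\mathrm{Aut}\,F|}\,[i^*F]\,z^{[F]},$$
where the central variable $z$ records the class in $K_0(S)$.

**Theorem 0.1.** *Let $\mathcal T_1,\dots,\mathcal T_l$ be finite sets of isomorphism classes in the heart of any bounded t-structure on $\mathrm D^b(S)$, with $\mathrm{Hom}(\mathcal T_a,\mathcal T_b)=0$ for $a<b$. Let $\mathcal T$ be the set of objects having an increasing filtration with successive quotients in $\mathcal T_1,\dots,\mathcal T_l$. Then*
$$\Psi(\mathcal T)=\Psi(\mathcal T_1)\star\cdots\star\Psi(\mathcal T_l).$$

By summation, this extends to infinite sets whenever the series make sense.

Suppose now that $S$ has a full strong exceptional collection of vector bundles. Let $\mathcal A$ be the corresponding heart of modules, or a shift of it. For a King stability $\zeta$, let $\mathcal A^\zeta$ be the set of $\zeta$-semistable objects.

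In §1 we define, by generators and relations, an algebra $\mathcal U$ with two parameters $u,v$, and a scattering diagram $\zeta\mapsto\Phi_\zeta$ with values in it. Each primitive character $\rho$ of a group $\mathrm{Pic}^0(E)(\mathbb F_{q^n})$ gives a specialization $\iota_\rho$ from $\mathcal U$ to $\mathcal H$.

**Theorem 0.2** (= Theorem 4.1). *For every $\zeta$, we have*
$$\Psi(\mathcal A^\zeta)=\prod_\rho\iota_\rho(\Phi_\zeta).$$

Thus one algebraic computation counts the semistable objects of every class with every prescribed restriction. The stability need not be generic and the moduli stack need not be smooth.

### 0.2. Applications to moduli spaces of Gieseker semistable sheaves

We now work over $\mathbb C$. For a constructible set $Y$, let $\mathrm{HD}(Y)\in\mathbb Z[u,v]$ be its Hodge–Deligne polynomial with compact supports. So $\mathrm{HD}(\mathbb A^1)=uv$ and $\mathrm{HD}(E)=(1-u)(1-v)$. Put $w=(uv)^{-1}$.

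Let $\gamma$ be the class of a semistable sheaf on $\mathbb P^2$ of rank $r$ and degree $d$, with $(r,d)\neq(0,0)$. The scattering diagram produces a symmetric function $\Omega_\gamma$ in several alphabets. An object $G\in\mathrm D^b(E)$ determines a product $P_G$ of Hall–Littlewood functions (§4.2). This product records only the classes, shifts and Jordan types of the stable constituents of $G$.

**Theorem 0.3.** *Let $\gamma$ be primitive, and let $G\in\mathrm D^b(E)$ be any object of rank $r$ and determinant $\mathcal O_E(d)$. The leaf $M_\gamma(G)=\{F\in M_\gamma\mid i^*F\cong G\}$ satisfies*
$$\mathrm{HD}(M_\gamma(G))=(uv)^{\delta}\,\langle\Omega_\gamma,P_G\rangle .$$
*Here $\delta$ is an explicit integer, equal to half the dimension of the leaf when the leaf is nonempty.*

In particular, $G$ is the restriction of a stable sheaf of class $\gamma$ if and only if the pairing is nonzero.

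**Theorem 0.4.** *If moreover $G$ is a direct sum of shifts of stable sheaves, then $(uv)^{-\delta}\,\mathrm{HD}(M_\gamma(G))$ is invariant under all permutations of $u,v,w$.*

The invariants of [B1] are recovered at $u=1$. Let $IP_\gamma(q)=\sum_j\dim IH^{2j}(M_\gamma)\,q^j$ if there are stable sheaves of class $\gamma$, and let $IP_\gamma=0$ otherwise. Put $[h]=(q^{h/2}-q^{-h/2})/(q^{1/2}-q^{-1/2})$.

**Theorem 0.5.** *Let $\gamma$ be as above, not necessarily primitive, and let $h=\gcd(r,3d)$. Then*
$$q^{(\chi(\gamma,\gamma)-1)/2}\,IP_\gamma(q)=[h]\,\langle\Omega_\gamma,p_h\rangle\big|_{u=1,\,v=q}\,,$$
*where $p_h$ is the power sum in the alphabet of semistable sheaves on $E$ of slope $3d/r$. The pairing lies in $\mathbb Z[u^{\pm1},v^{\pm1}]$. Hence $1+q+\dots+q^{h-1}$ divides $IP_\gamma(q)$.*

For $h=1$, let $M_\gamma^\circ$ be the open leaf, on which $F|_E$ is stable. Theorems 0.3–0.5 then give
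$$\sum_j b_{2j}(M_\gamma)\,q^{j}=\mathrm{HD}(M^\circ_\gamma)(1,q)=q^{\delta}\,\mathrm{HD}(M_\gamma^\circ)(q,q^{-1}).$$

These results concern Hodge–Deligne polynomials. We do not determine the mixed Hodge numbers degree by degree, and we do not lift the symmetry of Theorem 0.4 to cohomology.

### 0.3. Structure of the proof

Serre duality shows that restriction is surjective on the extension groups occurring in a Harder–Narasimhan filtration. It also computes the discrepancy between the two Hall products. This gives Theorem 0.1, which is the consistency statement.

The initial data are the simple objects of $\mathcal A$, which restrict to stable objects on $E$. Fourier analysis on Picard groups splits their contribution into commuting copies of one universal series. Uniqueness of factorization then gives Theorem 0.2.

### 0.4. Relations with previous works

**Wall-crossing.** Quantum torus wall-crossing on surfaces, under an $\mathrm{Ext}^2$ vanishing hypothesis, is developed in [B1, Mo]. The construction of a scattering diagram by factorizing one group element comes from Kontsevich–Soibelman [KS]; see also Bridgeland [Br].

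**The elliptic Hall algebra.** The relations of $\mathcal U$ inside a half-plane are those of Burban–Schiffmann [BS]. Their symmetry in $u,v,w$ is well known. We use Fratila's tensor decomposition of the Hall algebra of $\mathrm{Coh}(E)$ [F], also obtained in [KSV]. Pentagon identities in this algebra appear in [GM, Hu], and Zenkevich [Ze] relates it to wall-crossing in physics.

**Hodge theory.** Extracting a plethystic logarithm from generic eigenvalues is an idea of Hausel–Letellier–Rodriguez-Villegas [HLR]. Harder [Ha] proves a Lefschetz theorem which implies the symmetry of Theorem 0.4 for varieties with a log symplectic normal crossing compactification of pure weight one. Our argument uses no compactification.

**Divisibility.** In rank zero, the divisibility in Theorem 0.5 was conjectured in [CGKT] and is known; see [B2, Zh].

### 0.5. Plan of the paper

We define $\Phi_\zeta$ in §1 and prove Theorem 0.1 in §2. In §3 we describe $\mathcal H$. In §4 we prove Theorem 0.2 and extract its coefficients. The applications are in §5.

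## 1. The scattering diagram $\Phi_\zeta$

### 1.1. The algebra $\mathcal U$

Let $\widetilde M$ be the set of pairs consisting of a nonzero vector $(a,b)\in\mathbb Z^2$ and a *phase* $\phi\in\mathbb R$ such that $-b+a\sqrt{-1}$ has argument $\pi\phi$. A semistable object of $\mathrm D^b(E)$ has a class in $\widetilde M$, with $(a,b)$ its rank and degree. Sheaves have phases in $(0,1]$.

For $x\in\widetilde M$, let $\ell(x)$ be the divisibility of its vector. Let $x[1]$ have the opposite vector and phase $\phi(x)+1$. Positive multiples of $x$ have the same phase as $x$. If $|\phi(x)-\phi(y)|<1$, then $x+y$ is given the phase lying between $\phi(x)$ and $\phi(y)$.

Put
$$\kappa_r=(1-u^r)(1-v^r)(1-w^r),\qquad R=\mathbb Q[u^{\pm1},v^{\pm1}][\kappa_r^{-1}:r\geq1],\qquad K=\mathbb Q(u,v).$$

**Definition 1.1.** The $R$-algebra $\mathcal U_R$ has generators $t_x$, $x\in\widetilde M$, and the following relations for $\phi(x)\le\phi(y)$.

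* **(R1)** $[t_x,t_y]=0$ if $\phi(y)=\phi(x)$, or if $\phi(y)\geq\phi(x)+1$ and $y\neq x[1]$.
* **(R2)** $[t_x,t_{x[1]}]=\ell(x)/\kappa_{\ell(x)}$.
* **(R3)** Suppose that $0<\phi(y)-\phi(x)<1$, that $x$ or $y$ is primitive, and that the triangle $(0,x,x+y)$ has no interior lattice point. Then
$$[t_x,t_y]=(-1)^{\det(x,y)}\,\theta_{x+y}/\kappa_1 .$$
Here, for $e$ primitive, $\sum_{r\ge0}\theta_{re}s^r=\exp\big(\sum_{r\ge1}\kappa_rt_{re}s^r/r\big)$.

We set $\mathcal U=\mathcal U_R\otimes_RK$.

A monomial $t_{y_1}\cdots t_{y_l}$ is *ordered* if $\phi(y_1)\geq\dots\geq\phi(y_l)$. We identify monomials that differ by permuting factors of equal phase. The following result is proved in §3.4.

**Proposition 1.2.** *The ordered monomials form a basis of $\mathcal U$.*

The *symbol* $\mathrm{sy}\colon\mathcal U\to K[t_x:x\in\widetilde M]$ is the linear isomorphism sending an ordered monomial to the same commutative monomial.

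### 1.2. Factorization

For $x$ primitive, put
$$\mathsf E_x(z)=\exp\Big(-\sum_{r\geq1}t_{rx}\,z^r/r\Big).$$
Fix primitive elements $x_1,\dots,x_N$ and a linear form $\zeta\colon\mathbb Z^N\to\mathbb R$. By induction on the total degree, there is a unique factorization
$$\mathsf E_{x_1}(z_1)\cdots\mathsf E_{x_N}(z_N)=\Phi_+\,\Phi_\zeta\,\Phi_-\qquad\text{in }\mathcal U_R[[z_1,\dots,z_N]]\tag{1}$$
such that each factor has constant term $1$, and the other monomials $z^\gamma$ in the three factors satisfy $\zeta(\gamma)>0$, $\zeta(\gamma)=0$ and $\zeta(\gamma)<0$ respectively. The same uniqueness holds with coefficients in any algebra. The assignment $\zeta\mapsto\Phi_\zeta$ is our scattering diagram.

Let $\psi_n$ be the ring endomorphism sending $u,v,z_j,t_x$ to $u^n,v^n,z_j^n,t_{nx}$. Put $\mathrm{Log}=\sum_n\frac{\mu(n)}n\psi_n\circ\log$, with inverse $\mathrm{Exp}$, and define
$$\sum_\gamma\Omega^\zeta_\gamma\,z^\gamma=\kappa_1\,\mathrm{Log}\,\mathrm{sy}(\Phi_\zeta).\tag{2}$$

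For each primitive $x$, take an alphabet with power sums $p^{(x)}_r$. After computing (2), we view $\Omega_\gamma^\zeta$ as a symmetric function by the substitution
$$t_{rx}=(-1)^r\,p_r^{(x)}/\kappa_r .\tag{3}$$
We write $\langle-,-\rangle$ for the product of the usual Hall pairings over all alphabets.

**Lemma 1.3.** *The coefficients of $\Omega^\zeta_\gamma$ are invariant under permutations of $u,v,w$.*

*Proof.* The parameters enter the relations only through the $\kappa_r$. So $S_3$ acts on $\mathcal U$, fixing each $t_x$. This action fixes $\Phi_\zeta$ and commutes with $\mathrm{sy}$, with $\psi_n$ and with (3). ∎

## 2. Wall-crossing in the Hall algebra of $E$

### 2.1. The derived Hall algebra

In §§2–4.1 we work over the finite field $k$. Put
$$\chi_{\le1}(Y,X)=\sum_{j\le1}(-1)^j\dim\mathrm{Ext}^j(Y,X).$$
For $\xi\in\mathrm{Ext}^1(Y,X)$, let $X\to L_\xi\to Y$ be the corresponding triangle. We write $\mathrm{Av}_\xi$ for the average over $\mathrm{Ext}^1(Y,X)$.

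The complex vector space $\mathcal H$ has the product
$$[X]\star[Y]=\nu^{\chi(Y,X)}\,q^{-\chi_{\le1}(Y,X)}\,\mathrm{Av}_\xi\,[L_\xi].\tag{4}$$
This is Toën's associative product [T], written in the dual basis [XX] and twisted by the Euler form.

### 2.2. Proof of Theorem 0.1

Put $\mathsf r(F)=\nu^{\chi(F,F)}[i^*F]$.

**Proposition 2.1.** *Let $F_1,F_2\in\mathrm D^b(S)$ satisfy $\mathrm{Ext}^j(F_1,F_2)=0$ for all $j\le0$. Then*
$$\mathsf r(F_1)\star\mathsf r(F_2)=q^{-\chi_{\le1}(F_2,F_1)}\,\mathrm{Av}_{\xi\in\mathrm{Ext}^1(F_2,F_1)}\,\mathsf r(L_\xi).$$

*Proof.* Since $\mathcal O_S(-E)=K_S$, there is a long exact sequence
$$\cdots\to\mathrm{Ext}^j(F_2,F_1\otimes K_S)\to\mathrm{Ext}^j(F_2,F_1)\to\mathrm{Ext}^j(i^*F_2,i^*F_1)\to\cdots .$$
The first group is dual to $\mathrm{Ext}^{2-j}(F_1,F_2)$, so it vanishes for $j\geq2$. Hence restriction is surjective on $\mathrm{Ext}^1$, and the averages of $[i^*L_\xi]$ on $S$ and of $[L_\xi]$ on $E$ agree.

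Write $\chi_{ab}=\chi(F_a,F_b)$ and $c=\chi_{\le1}(F_2,F_1)$. The sequence and its truncation at degree $1$ give
$$\chi(i^*F_2,i^*F_1)=\chi_{21}-\chi_{12},\qquad \chi_{\le1}(i^*F_2,i^*F_1)=c-\chi_{12}.$$
The exponent of $\nu$ on the left side of the claim is therefore
$$\chi_{11}+\chi_{22}+(\chi_{21}-\chi_{12})-2(c-\chi_{12})=\chi(L_\xi,L_\xi)-2c,$$
as on the right side. ∎

*Proof of Theorem 0.1.* By induction we may take $l=2$. As $\mathrm{Hom}(\mathcal T_1,\mathcal T_2)=0$, each object of $\mathcal T$ has a unique filtration of the required form. Counting the groupoid of short exact sequences gives
$$\sum_{F\in\mathcal T}\frac{[F]}{|\mathrm{Aut}\,F|}=\sum_{F_1\in\mathcal T_1,\,F_2\in\mathcal T_2}\ \sum_{\xi\in\mathrm{Ext}^1(F_2,F_1)}\frac{[L_\xi]}{|\mathrm{Aut}\,F_1|\,|\mathrm{Aut}\,F_2|\,|\mathrm{Hom}(F_2,F_1)|}.$$
Negative Ext groups vanish in a heart. So $|\mathrm{Ext}^1|/|\mathrm{Hom}|=q^{-\chi_{\le1}}$, and Proposition 2.1 applies to every pair $(F_1,F_2)$. ∎

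## 3. The structure of $\mathcal H$

### 3.1. Products of semistable objects

Every object of $\mathrm D^b(E)$ is the direct sum of its Harder–Narasimhan factors. Their classes, in decreasing order of phase, form a convex path in $\mathbb Z^2$. We call the Euclidean length of this path the *length* of the object.

**Lemma 3.1.** *Let $X,Y$ be semistable, and suppose $\Delta=\phi(Y)-\phi(X)>0$.*

1. *We have $[Y]\star[X]=\nu^{-\chi(X,Y)}[X\oplus Y]$. This holds more generally if all phases of $Y$ exceed all phases of $X$.*
2. *If $\Delta>1$, then $[X]$ and $[Y]$ commute.*
3. *If $\Delta=1$ and $Y=B[1]$, then $[X]\star[Y]=\sum_{f\colon B\to X}[(\ker f)[1]]\star[\operatorname{coker}f]$.*
4. *If $\Delta<1$, then $[X]\star[Y]-[Y]\star[X]=\nu^{-\chi(X,Y)}\sum_{\xi\ne0}[L_\xi]$. For $\xi\neq0$, the path of $L_\xi$ lies in the triangle spanned by the path of $X\oplus Y$, and is strictly shorter than that path.*

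*Proof.* We have $\mathrm{Ext}^j(Y,X)=0$ for $j<\Delta$, and $\mathrm{Ext}^j(Y,X)$ is dual to $\mathrm{Ext}^{1-j}(X,Y)$. The four formulas follow from (4).

In case 4, the phases of $L_\xi$ lie in $[\phi(X),\phi(Y)]$, so its path lies in the triangle. It is strictly shorter unless it equals the path of $X\oplus Y$. Suppose that it does. Then the first factor $Y'$ of $L_\xi$ has the class of $Y$. The kernel of $Y'\to Y$ has phase $\phi(Y)$ and embeds in $X$, so it is zero. Hence $Y'\cong Y$ splits the extension. ∎

### 3.2. Generators

Fix $o\in E(k)$. Let $\sigma,\bar\sigma$ be the Frobenius eigenvalues of $E$, and put $A_r=\mathrm{Pic}^0(E)(\mathbb F_{q^r})$. So $q=\sigma\bar\sigma$ and $|A_r|=(1-\sigma^r)(1-\bar\sigma^r)$.

The *label* of an object $G$ is $\det G\otimes\mathcal O(-\deg(G)\,o)\in\mathrm{Pic}^0(E)$. The spherical twists in $\mathcal O_E$ and $\mathcal O_o$ preserve semistability and labels. The group that they generate acts transitively on the primitive elements of $\widetilde M$.

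It follows that, for $x$ primitive, the semistable objects of phase $\phi(x)$ form a category equivalent to torsion sheaves. This category is a direct sum of *blocks*, indexed through the labels by the closed points of $\mathrm{Pic}^0(E)$.

Consider a block with residue field of size $Q$. Its objects $G_\lambda$ are indexed by partitions. Its Hall algebra is the ring of symmetric functions, through
$$\frac{[G_\lambda]}{|\mathrm{Aut}\,G_\lambda|}=Q^{-n(\lambda)}P_\lambda(Q^{-1}),\qquad [G_\lambda]=Q^{|\lambda|+n(\lambda)}Q_\lambda(Q^{-1}).\tag{5}$$
Here $P_\lambda,Q_\lambda$ are the Hall–Littlewood functions [Ma, III.2–III.4].

For the pairing $([G],[G'])=\delta_{G,G'}|\mathrm{Aut}\,G|$, the coproduct adjoint to multiplication makes the power sums primitive, and $(p_r,p_r)=r/(Q^r-1)$. Sorting the maps $f$ in Lemma 3.1(3) by their images gives
$$a\star b[1]=\sum(a_{(2)},b_{(1)})\;b_{(2)}[1]\star a_{(1)} .$$
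Therefore
$$[p_r,p_s[1]]=\delta_{rs}\,\frac r{Q^r-1}.\tag{6}$$
A block commutes with the shift of every other block of the same phase.

If $a\in A_r$ lies over a closed point of degree $d$, let $p_r(x,a)$ be the power sum $p_{r/d}$ of the corresponding block of phase $\phi(x)$.

A character $\rho$ of $A_n$ is *primitive of level $n$* if its Frobenius orbit has $n$ elements. We choose one character in each such orbit. Up to Frobenius, each character of $A_r$ is $\rho\circ\mathrm{Nm}$ for a unique chosen $\rho$, whose level divides $r$. For $x$ primitive and $s\geq1$, define
$$t^\rho_{sx}=\frac{q^{ns/2}}{|A_{ns}|}\sum_{a\in A_{ns}}\rho(\mathrm{Nm}\,a)\,p_{ns}(x,a).\tag{7}$$
By Fourier inversion and Lemma 3.1(1), the ordered monomials in all the $t^\rho_y$ form a basis of $\mathcal H$.

We use the following theorem of Fratila [F, second theorem of the introduction, part (2)]. His generators $T^{\tilde\rho}$ are nonzero multiples of ours.

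> The subalgebras of the Hall algebra of $\mathrm{Coh}(E)$ generated by the $t^\rho_y$, for each fixed $\rho$, commute with one another. The Hall algebra is their restricted tensor product.

Comparing with our basis shows that each of these subalgebras is spanned by its own ordered monomials. Spherical twists transport both statements to any closed interval of phases of width less than $1$.

Let $G$ be stable over $k$, with primitive class $x$ and label $a\in A_1$. Put
$$\mathsf E_G(z)=\sum_{m\geq0}\frac{\nu^{m^2}}{|\mathrm{GL}_m(k)|}\,[G^{\oplus m}]\,z^m .$$
By (5), this equals $\sum_m\nu^me_mz^m=\exp\big(-\sum_rq^{r/2}p_r(x,a)z^r/r\big)$. Fourier inversion in (7) gives
$$q^{r/2}p_r(x,a)=\sum_{ns=r}\ \sum_{\rho\text{ of level }n}n\,\bar\rho(a)^s\,t^\rho_{sx}.$$
Hence
$$\mathsf E_G(z)=\prod_\rho\mathsf E_x^\rho\big(\bar\rho(a)z^{n}\big),\qquad \mathsf E^\rho_x(z)=\exp\Big(-\sum_{s\ge1}t^\rho_{sx}z^s/s\Big),\tag{8}$$
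where $n$ denotes the level of $\rho$.

### 3.3. Relations

Presentations inside a half-plane are given in [BS, F]. We need the relations between shifts as well, and we need exact signs at every level. So we derive them here.

**Proposition 3.2.** *If $\rho$ has level $n$, the $t^\rho_x$ satisfy* (R1)–(R3) *with $(u,v)=(\sigma^n,\bar\sigma^n)$. Elements attached to different $\rho$ commute.*

*Proof.* For equal phases, and for phase difference greater than $1$, all generators commute. For phase difference less than $1$, commutation of different characters is Fratila's theorem.

*Step 1: phase difference $1$.* The shift negates labels. Let $\eta,\eta'$ be the characters of $A_r$ induced by $\rho,\rho'$. By (6), the commutator of the corresponding generators of classes $rx$ and $rx[1]$ is
$$\frac{q^r}{(q^r-1)|A_r|^2}\sum_{j=0}^{r-1}\sum_{a\in A_r}\eta(a)\,\overline{\eta'}(\mathrm{Fr}^ja).$$
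This is zero if $\rho\ne\rho'$. If $\rho=\rho'$, it is $(r/n)/\kappa_r(\sigma,\bar\sigma)$. Generators of different degrees commute by (6). This proves (R1), (R2) and the last assertion.

*Step 2: the pentagon.* Let $\det(x,y)=1$ and $0<\phi(y)-\phi(x)<1$. Let $X,Y,Z$ be stable with label $0$ and classes $x,y,x+y$. By Lemma 3.1(4), $Z$ is the nonsplit extension of $Y$ by $X$.

An extension of $Y^{\oplus(b+c)}$ by $X^{\oplus(a+c)}$ is given by a matrix. If this matrix has rank $c$, the middle term is $X^{\oplus a}\oplus Z^{\oplus c}\oplus Y^{\oplus b}$. Counting such matrices gives
$$\mathsf E_X(z_1)\,\mathsf E_Y(z_2)=\mathsf E_Y(z_2)\,\mathsf E_Z(z_1z_2)\,\mathsf E_X(z_1).$$
Indeed, on both sides this object has coefficient
$$\frac{\nu^{a^2+b^2+c^2-ab-bc-ca}}{|\mathrm{GL}_a|\,|\mathrm{GL}_b|\,|\mathrm{GL}_c|}\,z_1^{a+c}z_2^{b+c}.$$
By (8) and the tensor decomposition, the same identity holds for $\mathsf E^\rho_x,\mathsf E^\rho_y,\mathsf E^\rho_{x+y}$. From now on we omit $\rho$, and we evaluate $\kappa_s$ at $(\sigma^n,\bar\sigma^n)$.

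The part linear in $z_1$ reads $\mathsf E_y(z)^{-1}t_x\,\mathsf E_y(z)=t_x+z\,t_{x+y}$. It also holds with $x+jy$ in place of $x$. So on the span of the $t_{x+jy}$ we have
$$\exp\Big(\sum_s\mathrm{ad}(t_{sy})\,z^s/s\Big)=1+zT,$$
where $T$ raises $j$ by one. We take logarithms, and treat the part linear in $z_2$ in the same way. This gives
$$[t_x,t_{sy}]=(-1)^s\,t_{x+sy},\qquad [t_{sx},t_y]=(-1)^s\,t_{sx+y}.\tag{9}$$

*Step 3: the remaining triangles.* A lattice triangle with no interior lattice point and with a primitive side has height one over one of its sides. So (9) leaves one case of (R3).

Let $e$ be primitive, with $\det(x,e)=1$ and $0<\phi(e)-\phi(x)<1$. For $m\in\mathbb Z$, let $y_m$ have vector $me-x$ and phase in $(\phi(e),\phi(e)+1)$. Put $C_m(x)=[t_x,t_{y_m}]$. We must show that
$$C_m(x)=(-1)^m\theta_{me}/\kappa_1 ,$$
where $\theta_0=1$ and $\theta_{me}=0$ for $m<0$. For $m\le0$ this is (R1) and (R2).

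Let $m>0$. The commutator is a combination of ordered monomials for the single character $\rho$, so its paths have vertices in $n\mathbb Z^2$. By Lemma 3.1(4) these paths are straight. Thus $C_m(x)$ is a polynomial without constant term in the $t_{se}$.

By (R2), $\mathrm{ad}(t_{se[-1]})$ acts on such polynomials as $(s/\kappa_s)\,\partial/\partial t_{se}$. It kills $t_{y_m}$ by (R1), and it sends $t_x$ to $(-1)^st_{x'}$ by (9), where $x'=x+se[-1]$. Therefore
$$\frac s{\kappa_s}\frac{\partial C_m(x)}{\partial t_{se}}=(-1)^s\,C_{m-s}(x').$$
The polynomials $(-1)^m\theta_{me}/\kappa_1$ satisfy the same recursion. Induction on $m$, for all $x$ at once, finishes the proof. ∎

We obtain ring homomorphisms $\iota_\rho\colon\mathcal U_R\to\mathcal H$ with commuting images. They send $t_x,u,v$ to $t^\rho_x,\sigma^n,\bar\sigma^n$.

### 3.4. Proof of Proposition 1.2

An identity in $\mathcal U$ holds in $\mathcal U_R$ after multiplication by a nonzero polynomial. It can then be specialized by $\iota_1$, where $1$ is the trivial character. The pairs $(\sigma,\bar\sigma)$ are Zariski dense, since every integer $a$ with $a^2<4p$ is the trace of an elliptic curve over $\mathbb F_p$. Linear independence of ordered monomials therefore follows from their independence in $\mathcal H$.

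The algebra with generators in an open half-plane and relations (R1), (R3) is spanned by ordered monomials [BS, §§5–6]. Our generators differ from those of [BS] by the signs $(-1)^{\ell(x)}$, and our product is the opposite one.

So for $0<\phi(y)-\phi(x)<1$, the commutator $[t_x,t_y]$ is a combination of ordered monomials. Define the length of a monomial as the sum of the norms of its vectors. By specialization and Lemma 3.1(4), all monomials in this combination are shorter than $t_xt_y$. For other phase differences the same holds by (R1) and (R2).

Only finitely many lengths lie below a given bound. Induction on the length, and then on the number of inversions, shows that ordered monomials span $\mathcal U$. ∎

## 4. The equality $\Psi(\mathcal A^\zeta)=\prod_\rho\iota_\rho(\Phi_\zeta)$

### 4.1. Initial data and proof of the main result

Let $\mathcal A$ be as in §0.1. It is the module category of a directed algebra. Its simple objects $X_1,\dots,X_N$ are exceptional, and we number them so that $\mathrm{Ext}^1(X_a,X_b)=0$ for $a\le b$. They identify $K_0(S)$ with $\mathbb Z^N$.

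The exact sequence of §2.2 shows that $i^*X_j$ has only scalar endomorphisms. So it is a shift of a stable sheaf, with a primitive class $x_j\in\widetilde M$. We use these $x_j$ in (1).

An object $F\in\mathcal A$ is *$\zeta$-semistable* if $\zeta(F)=0$ and $\zeta(F')\le0$ for all $F'\subset F$. Let $a(\gamma)\in A_1$ be the label of $i^*\gamma$. For $\rho$ of level $n$, extend $\iota_\rho$ by
$$\iota_\rho(z^\gamma)=\bar\rho(a(\gamma))\,z^{n\gamma}.$$

**Theorem 4.1.** *We have $\Psi(\mathcal A^\zeta)=\prod_\rho\iota_\rho(\Phi_\zeta)$ in $\mathcal H[[z_1,\dots,z_N]]$.*

*Proof.* The product converges, because there are finitely many characters of each level.

Every object of $\mathcal A$ has a filtration with successive quotients $X_1^{\oplus m_1},\dots,X_N^{\oplus m_N}$. Theorem 0.1, (8), (1) and Proposition 3.2 give
$$\Psi(\mathcal A)=\mathsf E_{i^*X_1}(z_1)\cdots\mathsf E_{i^*X_N}(z_N)=\prod_\rho\iota_\rho(\Phi_+)\,\prod_\rho\iota_\rho(\Phi_\zeta)\,\prod_\rho\iota_\rho(\Phi_-).$$

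Let $\mathcal A_+$ consist of the objects whose nonzero quotients all have $\zeta>0$. Let $\mathcal A_-$ consist of the objects whose nonzero subobjects all have $\zeta<0$. The Harder–Narasimhan filtration and Theorem 0.1 give
$$\Psi(\mathcal A)=\Psi(\mathcal A_+)\star\Psi(\mathcal A^\zeta)\star\Psi(\mathcal A_-).$$
Both factorizations have the form (1), so their middle factors agree. ∎

### 4.2. The fibers of restriction

Now let $S$, $E$ and $\mathcal A$ be defined over $\mathbb C$. Write an object $G\in\mathrm D^b(E)$ as $\bigoplus_jG_j$, where the $G_j$ are nonzero, lie in distinct blocks and have weakly decreasing phases. Let $S_j$ be the stable object of the $j$-th block, with class $y_j$ and label $a_j$. Let $\lambda_j$ be the partition of $G_j$, so that $\lambda_j=(1^m)$ means $G_j=S_j^{\oplus m}$. Put
$$P_G=\prod_jP^{(y_j)}_{\lambda_j}(w),\qquad e(G)=\sum_j\dim\mathrm{End}(G_j)+\sum_{j<l}\chi(G_l,G_j).$$

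Suppose that $[G]=i^*\gamma$ in $K_0(E)$, and define $\delta$ by
$$2\delta=2-\chi(\gamma,\gamma)-e(G).$$
This is an integer. To see it, note that $\varepsilon(a,b)=ab+a+b \bmod 2$ is a quadratic refinement of the determinant, equal to $1$ on primitive vectors. So $e(G)\equiv\varepsilon([G])$. Also $\chi(\gamma,\gamma)\equiv\varepsilon(i^*\gamma)$, since both sides have the same polarization and equal $1$ on the $X_j$.

Let $\gamma\in\mathbb N^N$ be nonzero with $\zeta(\gamma)=0$. We call $(\gamma,G)$ *generic* if $[G]=i^*\gamma$ and there is no class $\gamma'$ with
$$0<\gamma'<\gamma,\qquad\zeta(\gamma')=0,\qquad i^*\gamma'=\sum_jc_j[S_j]\ \text{ for some integers }0\le c_j\le|\lambda_j| .$$
If no $\gamma'$ satisfies the first two conditions, every $G$ of class $i^*\gamma$ is generic.

Let $Y$ be the constructible set of $\zeta$-semistable points $F$ of the representation variety with $i^*F\cong G$. Put $\mathfrak M^\zeta_\gamma(G)=[Y/\mathrm{GL}_\gamma]$ and $\mathrm{HD}(\mathfrak M^\zeta_\gamma(G))=\mathrm{HD}(Y)/\mathrm{HD}(\mathrm{GL}_\gamma)$.

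**Theorem 4.2.** *If $(\gamma,G)$ is generic, then*
$$(uv-1)\,\mathrm{HD}(\mathfrak M^\zeta_\gamma(G))=(uv)^\delta\,\langle\Omega^\zeta_\gamma,P_G\rangle,$$
*and both sides lie in $\mathbb Z[u^{\pm1},v^{\pm1}]$.*

We pass from finite fields to $\mathbb C$ by the following lemma.

**Lemma 4.3.** *Let a constructible set $Y$ and the curve $E$ be defined over a finitely generated ring $B\subset\mathbb C$. Let $f\in\mathbb Q(u,v)$ be symmetric in $u,v$, and let $D$ be a nonzero polynomial. Suppose that $|Y(k)|=f(\sigma,\bar\sigma)$ for every map from $B$ to a finite field $k$ with $D(\sigma,\bar\sigma)\neq0$. Then $\mathrm{HD}(Y)=f$.*

*Proof.* Enlarge $D$ so that $D$ and $Df$ are symmetric polynomials with integer coefficients. Then $D^2\,|Y(k)|=D\cdot(Df)$ at $(\sigma,\bar\sigma)$ for every $k$. Symmetric polynomials in $\sigma,\bar\sigma$ are polynomials in $|\mathbb A^1(k)|$ and $|E(k)|$.

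By Katz's theorem [HR, Appendix, Theorem 6.1.2], two classes in the Grothendieck ring of varieties that have the same point counts over all finite fields over $B$ have the same Hodge–Deligne polynomial. This gives $D^2\,\mathrm{HD}(Y)=D^2f$. ∎

*Proof of Theorem 4.2.* Spread out all the data over a ring $B$. After localizing $B$, the type of $G$ and the genericity persist over every finite field $k$. By Lemma 4.3 it is enough to count points. We may assume that the finitely many denominators needed to compute $\mathrm{sy}(\Phi_\zeta)$ up to degree $\gamma$ do not vanish at the relevant pairs $(\sigma^n,\bar\sigma^n)$.

*Step 1: taking a logarithm.* Sending ordered products to commutative products gives a linear isomorphism $\mathrm{Sy}$ from $\mathcal H$ to the tensor product of the Hall algebras of all blocks. By Lemma 3.1(1), the coefficient of $\prod_j[G_j]\,z^\gamma$ in $\mathrm{Sy}\,\Psi(\mathcal A^\zeta)$ is
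$$c=\nu^{\chi(\gamma,\gamma)+\sum_{j<l}\chi(G_l,G_j)}\,\frac{|Y(k)|}{|\mathrm{GL}_\gamma(k)|}.\tag{10}$$

The coefficient of $z^{\gamma'}$ in this series is homogeneous of degree $i^*\gamma'\in K_0(E)$. By genericity, $\prod_j[G_j]\,z^\gamma$ does not occur in a product of two or more nonconstant terms. So $c$ is also its coefficient in $\log\mathrm{Sy}\,\Psi(\mathcal A^\zeta)$.

Write $\log\mathrm{sy}(\Phi_\zeta)=\sum_\beta f_\beta z^\beta$. Since different characters commute, Theorem 4.1 shows that $c$ is the coefficient of $\prod_j[G_j]$ in
$$\sum_{n\mid\gamma}\ \sum_{\rho\text{ of level }n}\bar\rho(a(\gamma/n))\;\iota_\rho(f_{\gamma/n}).$$

*Step 2: summing over characters.* Set the power sums of all other blocks to zero, and write $p_{r,j}$ for those of the block of $S_j$. Let $\mathrm{ev}$ be the substitution
$$(u,v)\mapsto(\sigma,\bar\sigma),\qquad t_{rx}\mapsto\frac{q^{r/2}}{|A_r|}\sum_{j:\,y_j=x}p_{r,j}.$$

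By (7), $t^\rho_{sx}$ becomes $\mathrm{ev}(t_{nsx})$ with the $j$-th term multiplied by $\rho(a_j)^s$. A character $\rho$ of level $n$ can therefore contribute only if $n$ divides every $|\lambda_j|$, and the same is true of $\mathrm{ev}(\psi_nf_{\gamma/n})$. In that case $\rho$ contributes $\rho(b)$ times the coefficient in $\mathrm{ev}(\psi_nf_{\gamma/n})$, where
$$b=\sum_j\frac{|\lambda_j|}n\,a_j-a(\gamma/n)\in A_1 .$$

We have $nb=0$. If $mb=0$ with $0<m<n$, then $\gamma'=m\gamma/n$ contradicts genericity. So $b$ has order exactly $n$.

For $d\mid n$, the norm of $b$ from $A_n$ to $A_d$ is $(n/d)b$. The sum of all characters of $A_d$ at this element is $|A_1|$ if $d=1$, and $0$ otherwise. By Möbius inversion, and since primitive orbits have $n$ elements,
$$\sum_{\rho\text{ of level }n}\rho(b)=\frac{\mu(n)}n\,|A_1| .$$
As $\kappa_1(\sigma,\bar\sigma)=(1-q^{-1})|A_1|$, definition (2) shows that $(1-q^{-1})\,c$ is the coefficient of $\prod_j[G_j]$ in $\mathrm{ev}(\Omega^\zeta_\gamma)$.

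*Step 3: Hall–Littlewood duality.* By (3), $\mathrm{ev}$ sends $p_r^{(x)}$ to $\nu^r(1-w^r)\sum_{y_j=x}p_{r,j}$, with $w=q^{-1}$.

The bases $P_\lambda(w)$ and $Q_\lambda(w)$ are dual for the Hall pairing modified by $p_r\mapsto p_r/(1-w^r)$ [Ma, III.4]. Also, splitting an alphabet is adjoint to multiplication. So the coefficient of $\prod_jQ_{\lambda_j}(w)$ in $\mathrm{ev}(\Omega^\zeta_\gamma)$ is $\nu^{\sum_j|\lambda_j|}\langle\Omega^\zeta_\gamma,P_G\rangle$.

Using (5) and $\dim\mathrm{End}(G_j)=|\lambda_j|+2n(\lambda_j)$, we get
$$(1-q^{-1})\,c=\nu^{-\sum_j\dim\mathrm{End}(G_j)}\,\langle\Omega^\zeta_\gamma,P_G\rangle .$$
Together with (10) and Lemmas 1.3 and 4.3, this proves the formula.

*Step 4: integrality.* Every $F\in Y$ is indecomposable, since a proper summand would contradict genericity. So $\mathrm{GL}_\gamma/\mathbb G_m$ acts on $Y$ with unipotent stabilizers. The quotient stack is stratified by gerbes over varieties with unipotent bands. Its Hodge–Deligne function, which is the left side of the formula, therefore lies in $\mathbb Z[u^{\pm1},v^{\pm1}]$. ∎

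## 5. Applications to moduli spaces of Gieseker semistable sheaves

### 5.1. Symplectic leaves

Let $S=\mathbb P^2$ and let $\gamma$ be as in §0.2. We use the comparison between Gieseker, Bridgeland and King stability of [ABCH, §§6–8]; see [BMW] for rank zero.

> There are a shift $\mathcal A$ of a Beilinson heart and a weight $\zeta$ such that, for every class $c\gamma$ with $0<c\le1$, the $\zeta$-semistable objects are exactly the Gieseker semistable sheaves, with the same Jordan–Hölder factors.

These factors have classes proportional to $\gamma$. After a small perturbation of $\zeta$ inside $\gamma^\perp$, we may therefore assume that $\zeta$ vanishes only on classes proportional to $\gamma$. We set $\Omega_\gamma=\Omega^\zeta_\gamma$.

*Proof of Theorem 0.3.* If $\gamma$ is primitive, every $G$ of class $i^*\gamma$ is generic. The moduli stack is a trivial $\mathbb G_m$-gerbe over $M_\gamma$. So Theorem 4.2 gives the formula.

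It remains to identify $\delta$. Let $F\in M_\gamma(G)$. Since $\mathrm{Ext}^2(F,F)=0$, the sequence of §2.2 and duality show that $\mathrm{Ext}^j(G,G)=0$ for $j\neq0,1$. Hence $e(G)=\dim\mathrm{Ext}^1(G,G)$.

The same sequence shows that $\mathrm{Ext}^1(F,F)\to\mathrm{Ext}^1(G,G)$ has a one-dimensional cokernel. Its kernel thus has dimension $2-\chi(\gamma,\gamma)-e(G)=2\delta$. This kernel is the tangent space of the leaf, which is smooth [R]. ∎

*Proof of Theorem 0.4.* Here each $\lambda_j$ has the form $(1^{m_j})$, and $P_{(1^m)}=e_m$ does not depend on $w$. Apply Lemma 1.3. ∎

### 5.2. Intersection Betti numbers

**Lemma 5.1.** *Let $y_j$ be primitive and $m_j\ge1$, with $\sum_j m_jy_j=(r,3d)$ as vectors. Then there is a generic pair $(\gamma,G)$ with $G=\bigoplus_jS_j^{\oplus m_j}$, where the $S_j$ are distinct stable objects of classes $y_j$. Consequently, $\Omega_\gamma$ is a $\mathbb Z[u^{\pm1},v^{\pm1}]$-linear combination of integral symmetric functions.*

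*Proof.* Let $g$ be the largest integer dividing $\gamma$ and all the $m_j$. Choose $b\in\mathrm{Pic}^0(E)$ of order $g$. Choose the labels $a_j$ general subject to
$$\sum_j(m_j/g)\,a_j=a(\gamma/g)+b .$$
Then the $S_j$ are distinct. A relation violating genericity must have $(c_j)$ proportional to $(m_j)$. As $\gamma'$ is proportional to $\gamma$, this forces $\gamma'=(c/g)\gamma$ and $cb=0$ for some $0<c<g$, which is impossible.

Products of elementary symmetric functions form an integral basis, and the Hall pairing is unimodular. So the last claim follows from Theorem 4.2. ∎

*Proof of Theorem 0.5.* All series below are truncated above $\gamma$. We first sum over all restrictions, working over a finite field.

Let $\mathsf m\colon\mathcal H\to\mathbb C$ be the linear form with $\mathsf m[G]=1$. By (4), it is multiplicative on semistable objects of one phase. On a block, (5) gives
$$\mathsf m(e_m)=\prod_{j=1}^m(Q^j-1)^{-1}=e_m(Q^{-1},Q^{-2},\dots),\qquad\text{so}\qquad\mathsf m(p_s)=\frac1{Q^s-1}.$$
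Thus $\mathsf m(p_s(x,a))$ is independent of $a$, and $\mathsf m(t^\rho_y)=0$ for $\rho\neq1$. By Lemma 3.1(1), $\mathsf m$ kills every ordered monomial involving a nontrivial character. On ordered monomials for the trivial character,
$$\mathsf m(t_{y_1}\cdots t_{y_l})=\nu^{-\sum_{a<b}\det(y_b,y_a)}\prod_a\frac1{q^{\ell(y_a)/2}-q^{-\ell(y_a)/2}} .\tag{11}$$

Every nonzero class $\beta$ occurring in $\Phi_\zeta$ is proportional to $\gamma$, so $i^*\beta$ has nonzero vector. Hence the factors with $\rho\ne1$ in Theorem 4.1 contribute only their constant term $1$. Let $\mathfrak M_\beta$ be the stack of semistable sheaves. Lemma 4.3 gives
$$\sum_\beta(-q^{1/2})^{\chi(\beta,\beta)}\,\mathrm{HD}(\mathfrak M_\beta)\,z^\beta=\mathsf m(\mathrm{sy}\,\Phi_\zeta),\tag{12}$$
where now $q=uv$ and $\mathsf m$ is defined by (11). The parity computation of §4.2 shows that the half-integral powers of $q$ match.

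We have $\mathrm{sy}\,\Phi_\zeta=\mathrm{Exp}\big(\sum_\beta\Omega_\beta z^\beta/\kappa_1\big)$. Rewrite $\Omega_\beta$ in the $t_y$ using (3). Each $\kappa_s$ has a simple zero along $u=1$. By Lemma 5.1, which applies to each $\beta$, a monomial with $l$ factors in $\Omega_\beta/\kappa_1$ has a coefficient vanishing to order at least $l-1$ there. So only linear terms survive at $u=1$.

These terms are multiples of $t_{hx}$, where $h=h(\beta)$ is the divisibility of the vector of $i^*\beta$, and $x$ is a lift of the corresponding primitive vector.

A semistable restriction of a sheaf of class $\beta$ is itself a sheaf, because its zeroth cohomology is nonzero. By Theorem 4.2 and Lemma 5.1, only the lift $x$ with phase in $(0,1]$ contributes.

At $(u,v)=(1,q)$ we have $\kappa_h/\kappa_1=h[h]^2$, and the coefficient of $p_h$ in $\Omega_\beta$ is $\langle\Omega_\beta,p_h\rangle/h$. Therefore
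$$\mathrm{sy}\,\Phi_\zeta\big|_{u=1}=\mathrm{Exp}\Big(\sum_\beta(-1)^h[h]^2\langle\Omega_\beta,p_h\rangle\,t_{hx}\,z^\beta\Big).$$
On polynomials in the $t_{sx}$, the form $\mathsf m$ is multiplicative and commutes with the $\psi_n$. So at $u=1$ the series (12) equals
$$\mathrm{Exp}\Big(\sum_\beta\frac{(-1)^h\,[h]\,\langle\Omega_\beta,p_h\rangle}{q^{1/2}-q^{-1/2}}\,z^\beta\Big).$$

On the other hand, we apply Meinhardt's formula [Me], in the form given in [B1, §3.4], together with the Hodge–Tate property [B1, Theorem 0.2]. They say that (12) equals
$$\mathrm{Exp}\Big(-\sum_\beta\frac{(-q^{1/2})^{\chi(\beta,\beta)-1}\,IP_\beta(q)}{q^{1/2}-q^{-1/2}}\,z^\beta\Big).$$
By §4.2, $\chi(\beta,\beta)\equiv h\bmod2$. Comparing the two exponents proves the formula. Integrality of the pairing is Lemma 5.1. ∎

### 5.3. An example

The sheaves $I_p(1)$, for $p\in\mathbb P^2$, are the nonsplit extensions of $\mathcal O[1]$ by $T_{\mathbb P^2}(-1)$. These two objects are simple in a shifted Beilinson heart. Their restrictions have classes $(-1,0)$ and $(2,3)$. Hence
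$$\Omega_\gamma=\kappa_1\,\mathrm{sy}\,[t_{(2,3)},t_{(-1,0)}].$$
Applying $\mathrm{ad}(t_{(1,1)})$ to the relation $[t_{(1,2)},t_{(-1,0)}]=\theta_{(0,2)}/\kappa_1$ gives
$$[t_{(2,3)},t_{(-1,0)}]=-(u^{-1}+v^{-1}+w^{-1})\,t_{(1,3)}+\kappa_1\,t_{(0,1)}\,t_{(1,2)} .$$
Thus
$$\Omega_\gamma=(u^{-1}+v^{-1}+w^{-1})\,p_1^{(1,3)}+p_1^{(0,1)}\,p_1^{(1,2)} .$$

The first term gives $u^2v^2+u+v$ for the open leaf, which is $\mathrm{HD}(\mathbb P^2\setminus E)$. The second gives a single point over each $\mathcal O_p\oplus\mathcal O_E(1)(-p)$ with $p\in E$. At $u=1$, Theorem 0.5 returns the Poincaré polynomial $1+q+q^2$ of $M_\gamma=\mathbb P^2$.
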